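# On the Threshold of Quantum Reed–Muller Codes over Arbitrary Qubit Channels

Claude

*Autonomous unpublished manuscript*

*Abstract:* We determine the threshold of the constant-rate quantum Reed–Muller codes over every memoryless qubit channel. It is given by four single-letter inequalities. When all four hold strictly, the entanglement infidelity of the whole block vanishes faster than any inverse power of the length. When one is strictly violated, no decoder is reliable. We also compute the limiting coherent information of the code on both sides of the threshold. It follows that these codes achieve the coherent information, at the maximally mixed input, of every qubit channel. This was previously known for erasure and Pauli noise. The results hold for each fixed choice of stabilizer signs, including the standard one, and use no twirling, shared randomness or shared entanglement.

## I Introduction

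Quantum Reed–Muller (RM) codes [1] are among the oldest algebraic quantum codes. This paper answers the question of which memoryless qubit noise they can correct.

Classical RM codes achieve capacity over the erasure channel [2] and over all binary memoryless symmetric channels, for the bit error [3] and for the block error [4]. The known quantum consequences concern noise that reduces to a classical channel. The quantum erasure channel was treated in [5]. The closest work is that of Abdelhadi, Sandon, Abbe and Urbanke [6]. They found the region in which a quantum RM code identifies the error made by a Pauli channel, and this region reaches the hashing bound.

Amplitude damping and other non-Pauli channels have no such reduction. Random codes achieve their coherent information [7], and so do polar constructions adapted to the channel [8]. For RM codes with quantum outputs, Mandal and Pfister [9] proved that single bits, and small sets of bits, can be decoded up to the Holevo capacity of a symmetric binary classical-quantum channel. They left the block error open.

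A general quantum channel presents a further difficulty. Codes that differ only in the signs of their stabilizers are no longer equivalent. An average over the signs says nothing directly about the standard code, which is one of exponentially many.

Our main step deals with this difficulty. We cut the code into blocks, as in successive cancellation [10], and show that the earlier blocks randomize nearly all the signs of a typical block. A few erasures randomize the remaining signs exactly. The contribution of the atypical blocks is bounded by extrinsic information, which leads to a differential inequality in the erasure probability. The same blocks give the converse.

Several tools come from earlier work. Expressing the derivative of an entropy through extrinsic terms is the area theorem [11]; it was applied to the total correlation of the channel outputs in [12]. For the problem with averaged signs we use the observables and the orthogonal decomposition of [9], together with nesting and hypercontractive boosting from [3], [4], [13]. Subgroup obstructions appear classically in [6], [14]. Passing from bit to block error through weight enumerators follows [4], [13].

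Notations: $H$ is the von Neumann entropy, $I$ is mutual information and $h$ is the binary entropy, all in bits. The length is $n=2^m$. A quantity is *negligible* if it is $O(n^{-p})$ for every $p$. The letters $c,C$ denote positive constants, independent of $m$, which may change between occurrences. By *continuity* we mean the Alicki–Fannes inequality [15]: if two states differ by at most $\varepsilon\le1/2$ in trace norm, their values of $H(A|B)$ differ by at most $4\varepsilon\log\dim A+2h(\varepsilon)$.

## II Models and definitions

*1. Channel model:*

The channel $\mathcal N$ is given by an isometry $V$ from a qubit $A$ to finite-dimensional systems $BE$. The receiver holds $B$. Let $s_B,s_E$ be the entropies of $B,E$ for a maximally mixed input, and put

$$I_c=s_B-s_E .$$

For $P\in\{X,Y,Z\}$, let $\chi_P$ be the Holevo information of $E$ when the input is a uniformly chosen eigenvector of $P$. A pure input gives equal entropies to $B$ and $E$. Hence the corresponding Holevo information of $B$ is $\chi_P+I_c$.

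*2. The code:*

$RM(r,m)$ consists of the evaluations on $\mathbb F_2^m$ of the polynomials of degree at most $r$. Its dual is $RM(m-r-1,m)$ and its minimum distance is $2^{m-r}$.

Label $X,Z,Y$ by $(1,0),(0,1),(1,1)\in\mathbb F_2^2$. For $r_1+r_2<m$, the Pauli operators labelled by

$$S=RM(r_1,m)\times RM(r_2,m)$$

commute. A quantum RM code is any one of their joint eigenspaces, that is, any choice of *signs*. It encodes $k=n-\dim S$ qubits.

We consider sequences in which the rates of $RM(r_1,m)$ and $RM(r_2,m)$ tend to $a>0$ and $b>0$, with

$$Q=1-a-b>0 .$$

Thus $a$ and $b$ are the fractions of $X$-type and $Z$-type checks, and $Q$ is the quantum rate. By the central limit theorem every such pair occurs, and $r_i=m/2+O(\sqrt m)$.

*3. The total correlation and the extrinsic information:*

Let a reference $L$ be maximally entangled with the code, and send qubit $A_j$ to $B_jE_j$. Every $A_j$ is maximally mixed. Define

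$$T=k+\sum_jH(E_j)-H(LE^n). \tag{1}$$

Then $T\ge I(L;E^n)\ge0$, and $H(LE^n)=H(B^n)$ by purity.

We shall also erase a random set $\Lambda$, which contains each position independently with probability $t$. At an erased position the environment receives $A_j$ itself. Let $T(t)$ be the mean of (1) over $\Lambda$.

Let $W_j$ consist of $L$ and all the environments except the $j$th. The *extrinsic information* at $j$ is $I(A_j;W_j)$. Erasing position $j$ increases (1) by $I(A_j;W_j)-I(E_j;W_j)$, where $E_j$ is the unerased environment. Therefore

$$T'(t)=\sum_j\mathbb E\,[I(A_j;W_j)-I(E_j;W_j)]\ \ge0 . \tag{2}$$

*4. An auxiliary classical-quantum channel:*

Let $G=\mathbb F_2^g$ with $g\in\{1,2\}$. A *covariant channel* maps $x\in G$ to $\rho_x=U_x\rho U_x^\dagger$, where $U$ is a finite-dimensional projective unitary representation. For a subgroup $K\subseteq G$, let $I_K$ be the Holevo information of an input uniform on $K$. Flagged erasures of probability $t$ preserve covariance and multiply $I_K$ by $1-t$. We denote a uniform codeword by $\mathbf x$ and the output systems by $\mathbf O$.

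The main example takes $\rho$ to be the Choi state of $\mathcal N$ on $A'B$, with the Pauli operators acting on $A'$. Here $H(\rho)=s_E$, so

$$I_{\langle P\rangle}=1-\chi_P,\qquad I_G=1+I_c . \tag{3}$$

Use the symplectic dual $S^\perp$, of dimension $n+k$, as a classical code for this channel. Averaging over $S^\perp$ retains exactly the Pauli components in $S$. The average output is therefore

$$\mathbb E_\xi\big[\pi_\xi\otimes\mathcal N^{\otimes n}(\pi_\xi^{\mathsf T})\big],$$

where $\xi$ is a uniform choice of signs and $\pi_\xi$ is the normalized code projector. Transposition permutes these projectors, so this state has entropy $n+\mathbb E_\xi H(B^n)$. It follows that

$$H(\mathbf x|\mathbf O)=k+ns_E-\mathbb E_\xi H(B^n)=\mathbb E_\xi T . \tag{4}$$

The equality of the two outer terms also holds with any fixed erased set, by the same computation.

## III The threshold of quantum Reed–Muller codes

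Put $b_X=b$, $b_Z=a$, $b_Y=\max(a,b)$ and

$$v=\max_P(\chi_P-b_P),\qquad \tau=\max\{0,\ v,\ Q-I_c\}.$$

***Proposition:*** *For every qubit channel and every sequence of choices of signs, the following hold.*

*(a) $T/n\to\tau$, and the coherent information of the code satisfies*

$$\frac{H(B^n)-H(E^n)}n\ \longrightarrow\ \max\{Q,\ v,\ -I_c\}-\tau . \tag{5}$$

*(b) There are decoders with negligible entanglement infidelity if*

$$Q<I_c,\qquad \chi_X<b,\qquad \chi_Z<a,\qquad \chi_Y<\max(a,b). \tag{6}$$

*(c) If any inequality in (6) is strictly reversed, the entanglement infidelity of every decoder is bounded away from zero for large $m$.*

***Corollary:*** *For every qubit channel and every $0<Q<I_c$, some sequence of quantum RM codes with the standard signs has limiting rate $Q$ and negligible entanglement infidelity.*

Proof of the corollary: Independent input bits satisfy $I(x_1x_2;O)\le I(x_1;O|x_2)+I(x_2;O|x_1)$. By (3), this gives

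$$\chi_P+\chi_{P'}\le1-I_c\qquad(P\ne P'). \tag{7}$$

With $e=(I_c-Q)/2$, the choice $b=\chi_X+e$, $a=1-I_c-\chi_X+e$ satisfies (6). ∎

The proof of the proposition uses three lemmas. The first is proved in Appendix A, the second in Appendices B–D and the third in Appendix E.

**Lemma 1.** *Fix $0<z<1$ and $c>0$. Let $\nu\le0.6m$, and let $\ell\ge0$ be an integer with $(m+\ell)/2-\nu\ge c\sqrt m\log m$. Then the sum of $z^{|\mathbf x|}$ over the nonzero $\mathbf x\in RM(\nu,m)^2$ of symbol weight $|\mathbf x|\le2^{m-\ell}$ is negligible.*

**Lemma 2.** *Use $\mathcal C=\prod_{i=1}^gRM(\nu_i,m)$ over a covariant channel, and suppose that the component rates converge in $(0,1)$. Let $R_K=\lim n^{-1}\dim(\mathcal C\cap K^n)$. Then*

$$H(\mathbf x|\mathbf O)/n\to\max_K(R_K-I_K).$$

*If $R_K<I_K$ for every $K\neq0$, then the optimal block error probability and $H(\mathbf x|\mathbf O)$ are negligible.*

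**Lemma 3.** *If $I_c>0$, there is a constant $C$ with the following property. For every state on $AW$ with $A$ maximally mixed, and every integer $\ell\ge1$,*

$$I(A;W)\le C\ell^3\,[I(A;W)-I(E;W)]+C2^{-\ell/C}.$$

For $\mathcal C=S^\perp$ we have $R_{\langle P\rangle}=1-b_P$ and $R_G=1+Q$. Thus (3), (4) and Lemma 2 give $\mathbb E_\xi T/n\to\tau$. Our task is to remove the average.

Proof of the proposition:

*Step 1. The blocks.* Let $d=\lfloor m^{2/3}\rfloor$. The first $d$ coordinates divide $\mathbb F_2^m$ into blocks $u\in\{0,1\}^d$ of length $n'=2^{m-d}$. Order the blocks lexicographically, and let $w(u)$ be the number of zeros of $u$.

Every polynomial has a unique expansion

$$f(u,y)=\sum_{u'}g_{u'}(y)\prod_{i:\,u'_i=0}(1+u_i).$$

It has degree at most $r$ exactly when $\deg g_{u'}\le r-w(u')$ for all $u'$. The product indexed by $u'$ equals one on block $u'$ and vanishes on all later blocks. Consequently, the elements of $S$ supported on the blocks up to $u$ restrict on block $u$ to

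$$S_u=RM(r_1-w(u),m-d)\times RM(r_2-w(u),m-d).$$

The elements supported on block $u$ alone form

$$S^0=RM(r_1-d,m-d)\times RM(r_2-d,m-d).$$

Call $u$ *typical* if $|w(u)-d/2|\le m^{2/5}$. By Hoeffding's inequality, the fraction of atypical blocks is at most

$$\eta=2\exp(-2m^{2/15}).$$

For typical blocks, the component rates of $S_u$ tend uniformly to $a,b$. Since $a+b<1$, the operators in $S_u$ commute for large $m$. Lemma 2 applies uniformly to these blocks, because it applies to every sequence of them.

Let $r=\max(r_1,r_2)$. Call a block *clean* if no nonzero word of $RM(r-d,m-d)$ on that block vanishes on $\Lambda$. The probability of not being clean is at most $\sum_{\mathbf x\ne0}(1-t)^{|\mathbf x|}$. We have $(m-d)/2-(r-d)=d/2-O(\sqrt m)$. So Lemma 1, with $\ell=0$, shows that this probability is negligible when $t$ is bounded away from zero.

*Step 2. A typical block has random signs.* Fix $\Lambda$. The chain rule gives

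$$T=\sum_uD_u,\qquad D_u=\sum_{j\in u}H(E_j)-H(E_u|LE_{>u}).$$

By data processing and purity,

$$H(E_u|LE_{>u})\ge H(E_u|LA_{>u})=H(A_{<u}B_u)-H(A_{\le u}). \tag{8}$$

The state of $A_{\le u}$ is the normalized projector of the stabilizers supported there. If $u$ is typical, the operators of $S_u$, acting on block $u$, commute with these stabilizers. Measuring them leaves the average state unchanged. The outcome $\xi$ is uniform among the signs for $S_u$ that agree with the given signs on $S^0$.

After the measurement, the stabilizer group splits between $A_{<u}$ and $A_u$. Thus the state of $A_{\le u}$ is

$$\mathbb E_\xi[\pi^{<}_\xi\otimes\pi_\xi].$$

The states $\pi_\xi^<$ are mutually orthogonal, because each sign in $\xi$ fixes the eigenvalue of the remaining part of a stabilizer. The right side of (8) is therefore $\mathbb E_\xi[H(B_u)_\xi-H(\pi_\xi)]$. Write $T_u(\xi)$ for the quantity (1) of the code $S_u$ with signs $\xi$. We have shown that

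$$D_u\le\mathbb E_\xi T_u(\xi). \tag{9}$$

Suppose that $u$ is also clean. Then restriction to $\Lambda\cap u$ is injective on $S^0$. Pauli operators supported on $\Lambda\cap u$ can consequently change the signs of $S^0$ in every possible way. They do not change $T_u$, since they act on erased qubits.

Hence the average in (9) equals the average over *all* signs of $S_u$. By (4), it is the conditional entropy of the classical code $S_u^\perp$ with erased set $\Lambda\cap u$. Let $H_u(t)$ be the mean of this conditional entropy over $\Lambda$.

*Step 3. Upper bounds.* For every block, strong subadditivity and data processing give

$$D_u\le\sum_{j\in u}I(A_j;W_j)\le2n'.$$

We use this bound for the blocks that are atypical or not clean. The latter have a negligible expected contribution.

The space $S$ is invariant under translations, and Step 2 allowed arbitrary signs. We may therefore translate the block labels by a uniform element of $\mathbb F_2^d$. Each position then lies in an atypical block with probability at most $\eta$. Averaging gives

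$$T(t)\le\sum_{u\text{ typical}}H_u(t)+\eta\sum_j\mathbb E\,I(A_j;W_j)+\text{negligible}. \tag{10}$$

The middle term is at most $2\eta n$. By (2), (10) and Lemma 2, for each $t>0$,

$$\limsup T(0)/n\le\max_K\,[R_K-(1-t)I_K].$$

Letting $t\to0$ proves $\limsup T/n\le\tau$.

Now assume (6). Choose $\delta>0$ with $R_K<(1-2\delta)I_K$ for all $K\ne0$. The first sum in (10) is then negligible, uniformly for $t\in[\delta,2\delta]$. Apply Lemma 3 with $\ell=m^2$ to the second sum and use (2). On this interval we obtain

$$T(t)\le\zeta+\eta'\,T'(t),\qquad \eta'=Cm^6\eta,$$

where $\zeta$ is negligible and independent of $t$. Thus $(T(t)-\zeta)e^{-t/\eta'}$ is nondecreasing there, and

$$T(0)\le T(\delta)\le\zeta+2n\,e^{-\delta/\eta'}.$$

This is negligible, because $1/\eta'$ grows faster than every power of $m$.

There is always a decoder with entanglement infidelity $O(\sqrt{I(L;E^n)})$ [16]. Since $I(L;E^n)\le T$, part (b) follows.

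*Step 4. Lower bounds.* We have $T\ge0$, and $H(B^n)\le ns_B$ gives $T\ge k-nI_c$. It remains to prove $\liminf T/n\ge\chi_P-b_P$ for each $P$ with $\chi_P-b_P>Q-I_c$.

The stabilizers consisting only of factors $P$ and identities form an RM code. Its order $r_P$ is $r_1$, $r_2$ or $\min(r_1,r_2)$ for $P=X,Z,Y$ respectively. Its limiting rate is $a_P=a+b-b_P$. Our assumption on $P$ implies that, for all small $t>0$,

$$1-a_P<(1-t)(\chi_P+I_c). \tag{11}$$

Suppose first that every qubit is measured in the basis of $P$ before entering the channel. The outcome has entropy $n(1-a_P)+o(n)$. Given the outcome, $L$ is pure and $E^n$ is a product state. In this modified experiment,

$$H(LE^n)\le n(1-a_P+s_E-\chi_P)+o(n). \tag{12}$$

We show that the measurements have little effect on $H(LE^n)$. Introduce them block by block, in order, copying the outcomes coherently to a record held by the receiver. Choose $\Lambda$ with parameter $t$, but use it only to mark positions, without erasing them.

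Measuring one qubit $j$ leaves the state of $W_j$ unchanged, so it changes $H(LE^n)$ by at most $2\log\dim E$. Use this bound on $\Lambda$ and on the blocks that are atypical or not clean. The expected total cost is at most $Ctn+o(n)$.

Now let $u$ be typical and clean, and put $J=u\setminus\Lambda$. Consider the joint state of $A_J$ and the record of the earlier blocks. Its Pauli expansion involves only stabilizers that are supported on those blocks and $J$, and that have type $P$ on the earlier blocks.

Reduce such a stabilizer modulo $\langle P\rangle$ at each position. The result is a word of $RM(r,m)$ supported in $J$, and it is zero because $u$ is clean. Hence this joint state is diagonal in the basis of $P$. The basis string $\mathbf y$ on $J$ is also uniform, since no nontrivial stabilizer is supported in $J$.

By Step 1, the record determines the coset of $\mathbf y$ modulo the restriction to $J$ of $RM(r_P-w(u),m-d)^\perp$. Before restriction, this code has limiting rate $1-a_P$. Choose a uniform member $\mathbf y+\mathbf x$ of the coset. The receiver then faces the covariant channel

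$$x\longmapsto\tfrac12\sum_y|y+x\rangle\langle y+x|\otimes\mathcal N(|y\rangle\langle y|),$$

with the positions in $\Lambda$ unused. Its Holevo information is $\chi_P+I_c$. By (11) and Lemma 2, some measurement $\{M_{\mathbf y}\}$ on the record and $B_J$ finds $\mathbf y$ with error $o(1)$, on average over $\Lambda$.

Let $\psi$ be the global pure state before the channel, and let $\Pi_{\mathbf y}$ be the basis projectors on $A_J$. Compare the unit vectors

$$\sum_{\mathbf y}|\mathbf y\rangle\otimes\sqrt{M_{\mathbf y}}\,V^{\otimes n}\psi
\qquad\text{and}\qquad
\sum_{\mathbf y}|\mathbf y\rangle\otimes V^{\otimes n}\Pi_{\mathbf y}\psi .$$

The first has the same $LE^n$ marginal as the experiment in which $J$ is not measured. The second describes the experiment in which it is. By the diagonal form just proved and $\sqrt{M_{\mathbf y}}\ge M_{\mathbf y}$, their inner product is at least the success probability.

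The two $LE^n$ marginals are therefore $o(1)$ apart on average. They agree exactly when $E_J$ is removed. Continuity, applied to the conditional entropy of $E_J$, bounds the expected change of $H(LE^n)$ by $o(n')$.

Sum over the blocks and let $t\to0$. Then (12) holds for the original experiment. Substitution in (1) gives $\liminf T/n\ge\chi_P-b_P$. Hence $T/n\to\tau$.

*Step 5. The coherent information.* The limit just proved holds for every channel, so we may exchange $B$ and $E$. This replaces $I_c$ by $-I_c$ and $v$ by $v+I_c$. The corresponding total correlation $T^c$ satisfies

$$T^c/n\to\max\{0,\ v+I_c,\ Q+I_c\}.$$

By (1), $H(B^n)-H(E^n)=T^c-T-nI_c$. This proves (5) and completes (a).

Under the hypothesis of (c), $\tau>0$. Each of $Q-\tau$, $v-\tau$ and $-I_c-\tau$ is then smaller than $Q$, and so is the limit (5). If the infidelity vanished along a subsequence, data processing and continuity would give $H(B^n)-H(E^n)\ge k-o(n)$ along it. This proves (c). ∎

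Remarks: For Pauli channels, (6) is the region found in [6]. Part (c) shows that degenerate decoding does not enlarge it.

For the symmetric codes $r_1=r_2$, the threshold rate is

$$\min\{I_c,\ 1-2\max_P\chi_P\},$$

when this number is positive. By (7), it equals $I_c$ whenever the largest $\chi_P$ is attained twice.

This happens for amplitude damping with probability $\gamma$. Put $q=\sqrt{\gamma(1-\gamma)}$ and $f(x)=h((1-\sqrt{1-x^2})/2)$. Then $\chi_X=\chi_Y=s_E-f(q)$ and $\chi_Z=s_E-f(2q)/2$. The function $f$ is convex [17] and $f(0)=0$, so $\chi_Z\le\chi_X$. For $\gamma<1/2$, the symmetric codes thus have threshold rate exactly $h((1-\gamma)/2)-h(\gamma/2)$.

## IV Conclusions

The threshold and the limiting coherent information of a constant-rate quantum RM code depend on a qubit channel only through $I_c,\chi_X,\chi_Y,\chi_Z$. They do not depend on the stabilizer signs. A suitable pair of orders achieves $I_c$, which is the quantum capacity whenever the channel is degradable and the maximally mixed input is optimal. For other channels the capacity can exceed $I_c$, and (c) shows that these codes alone do not.

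The decoders obtained here are not claimed to be efficient. On the boundary of (6) we determine the limit (5), but not the fidelity.

## Appendix A

Proof of Lemma 1:

We use the derivative method of [18], [19]. Let $f\in RM(\nu,m)$ have weight at most $2^{m-i}$, where $i\ge\ell$, and put $p=\max(i-2,0)$. For independent uniform directions $v_1,\dots,v_p$, define

$$Df(x)=\sum_{J\subseteq[p]}f\Big(x+\sum_{j\in J}v_j\Big).$$

Each argument with $J\neq\emptyset$ is uniform, so $\Pr[Df(x)\ne f(x)]\le1/4$. The majority of $8m$ independent derivatives fails at a given point with probability at most $e^{-m}<2^{-m}$. Hence some such majority equals $f$ everywhere.

A derivative is either zero or a polynomial of degree at most $\nu-p$ on a quotient space of dimension $m-p$. The logarithm of the number of possible $f$ is therefore at most

$$8m\,[m^2+\dim RM(\nu-p,m-p)].$$

By Hoeffding's inequality and the hypothesis, this dimension is at most $2^{m-i}e^{-c\log^2m}$. Nonzero words occur only when $2^{m-i}\ge2^{m-\nu}\ge n^{0.4}$. Thus the number of pairs with symbol weight in $(2^{m-i-1},2^{m-i}]$ is $2^{o(2^{m-i})}$, uniformly in the relevant $i$. The sum in the lemma is at most $(m+1)e^{-cn^{0.4}}$. ∎

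## Appendix B

Proof of the limit in Lemma 2:

*1. A recursion.* Fix a nontrivial character $\gamma:G\to\{\pm1\}$. Define

$$M_\gamma=\max_f\ \mathbb E\operatorname{Tr}\rho_{\mathbf x}\,(2\gamma(x_0)f-f^2),$$

where $f$ is Hermitian and acts on the outputs $\mathbf O'$ other than $O_0$. Thus $1-M_\gamma$ is a minimum mean squared error.

Clipping the spectrum allows $-1\le f\le1$. Averaging over the code allows $U_{\mathbf x}^\dagger fU_{\mathbf x}=\gamma(x_0)f$ for every codeword. Write $\langle\cdot\rangle$ for expectation in the product of the states $\rho$, and put $\|f\|^2=\langle f^\dagger f\rangle$. Optimality under scaling gives

$$\langle f\rangle=\langle f^2\rangle=M_\gamma .$$

Let $\mathsf E_jf=\operatorname{Tr}_j[\rho^{(j)}f]\otimes1_j$, where $\rho^{(j)}$ is $\rho$ at position $j$. The components

$$f_J=\prod_{j\in J}(1-\mathsf E_j)\prod_{j\notin J}\mathsf E_j\,f$$

are orthogonal and sum to $f$.

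Keep the orders $\nu_i$ fixed and increase $m$ by one. Each linear hyperplane of $\mathbb F_2^{m+1}$ carries a copy of the old code. Place a copy of $f$ on each hyperplane by a linear isomorphism, and let $\bar f$ be the average.

A set $J$ lies in at most a fraction $2^{-\dim J}$ of the hyperplanes, where $\dim J$ is the dimension of its span. Cauchy–Schwarz, applied to each component, gives

$$\operatorname{Var}\bar f\le\sum_{J\ne\emptyset}2^{-\dim J}\|f_J\|^2 . \tag{13}$$

If $M_\gamma>0$, the best multiple of $\bar f$ shows that the new optimum satisfies

$$M_\gamma^+\ge M_\gamma^2/(M_\gamma^2+\operatorname{Var}\bar f). \tag{14}$$

The sets $J$ exclude the origin, so (13) is at most $M_\gamma(1-M_\gamma)/2$. The odds $M_\gamma/(1-M_\gamma)$ therefore at least double at each step. In particular, the sum of $M_\gamma(1-M_\gamma)$ over successive values of $m$ is at most $4$.

*2. The area argument.* Add erasures of probability $t$, and define

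$$\varphi_K(t)=n^{-1}H(\mathbf x\mid\mathbf O,\ \mathbf x+K^n).$$

This is the normalized conditional entropy of the subcode $\mathcal C\cap K^n$. By transitivity,

$$\varphi_G'(t)=H(O_0|\mathbf O')-H(\rho), \tag{15}$$

where $O_0$ is unerased. The same identity holds for each subcode. Hence $\varphi_K$ is convex, with slope in $[0,I_K]$, and $\varphi_K(1)\to R_K$. Since $\varphi_G\ge\varphi_K$, the lower bound in Lemma 2 follows.

For the upper bound, it suffices to show that every subsequence has a further subsequence satisfying it. By the recursion, some $m'\in(m-m^{1/4},m]$ satisfies

$$\int_0^1\sum_\gamma M_\gamma(1-M_\gamma)\,dt=O(m^{-1/4}).$$

Replacing $m$ by $m'$ preserves the limiting rates. It can only increase $\varphi_G$, by subadditivity over subcubes. So we work with $m'$.

Pass to a subsequence on which the integrand tends to zero almost everywhere and each $\varphi_K$ converges uniformly to a convex function $\Phi_K$. Fix $t\in(0,1)$ where the integrand tends to zero and every $\Phi_K$ is differentiable. Along a further subsequence, every $M_\gamma$ tends to $0$ or $1$.

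If $M_\gamma\to1$, measuring the sign of $f$ determines $\gamma(x_0)$ with error at most $1-M_\gamma$. Thus $H(\gamma(x_0)|\mathbf O')\to0$.

If $M_\gamma\to0$, let $\sigma_x$ be the state of $\mathbf O'$ given $x_0=x$. Taking $f$ proportional to the sign of $\mathbb E_x\gamma(x)\sigma_x$ gives

$$\|\mathbb E_x\gamma(x)\sigma_x\|_1^2\le M_\gamma\to0 .$$

In this case $H(\gamma(x_0)|\mathbf O')\to1$ by continuity.

By subadditivity, the characters of the first kind, together with the trivial character, form a group. Let $K$ be their common kernel. Then $H(x_0+K|\mathbf O')\to0$. Fourier inversion and continuity give $I(x_0;\mathbf O'|x_0+K)\to0$. These facts and (15) imply

$$\Phi_G(t)=\Phi_K(t),\qquad\Phi_G'(t)=I_K .$$

The functions $\Phi_G\ge\Phi_K$ touch at $t$, so $\Phi_K'(t)=I_K$ as well. By convexity and the slope bound, $\Phi_K$ has this slope throughout $[t,1]$. Thus

$$\Phi_G(t)=R_K-(1-t)I_K. \tag{16}$$

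Letting $t\to0$ proves the upper bound. ∎

We record one more consequence. Suppose $R_K<I_K$ for all $K\ne0$. For small $t$, (16) and $\Phi_G\ge0$ force $K=0$. The quantity $M_\gamma$ cannot decrease when $m$ increases or erasures are removed. Hence, for the original sequence,

$$M_\gamma\to1\quad\text{for every }\gamma. \tag{17}$$

## Appendix C

Decay of the symbol error:

Assume the strict inequalities of Lemma 2. Let $D$ be the output dimension, and put

$$\tilde\rho_x=(1-\delta)\rho_x+\lambda1,\qquad\lambda=\delta/D,\qquad p=\lceil\delta\sqrt m\rceil .$$

For small fixed $\delta>0$, the strict inequalities persist for this channel and for the code with the same orders in $m-2p$ variables. In this appendix all quantities refer to $\tilde\rho$. We prove that, with $m$ variables,

$$1-M_\gamma\le2^{-c\sqrt m\log m}. \tag{18}$$

Say that $f$ has degree at most $\ell$ if $f_J=0$ for $|J|>\ell$. For $\ell\geq1$, two such operators satisfy

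$$\|ff'\|\le C^\ell\|f\|\,\|f'\|. \tag{19}$$

Indeed, the operator norm of $f_J$ is at most $\lambda^{-\ell/2}\|f_J\|$. Also, $f_Jf'_{J'}$ has components only on sets between $J\triangle J'$ and $J\cup J'$.

Take independent real variables $y_j$ with mean zero and $y_j^2=1+y_j$. The monomials $y_J$ are orthonormal, and $y_Jy_{J'}$ is the sum of the monomials on exactly those intermediate sets. The triangle inequality in each component gives

$$\|ff'\|\le\lambda^{-\ell/2}\Big\|\Big(\sum_J\|f_J\|y_J\Big)\Big(\sum_J\|f'_J\|y_J\Big)\Big\|_2 .$$

A multilinear polynomial $q$ of degree $\ell$ in these variables satisfies $\|q\|_4\le C^\ell\|q\|_2$ [20, Chapter 10]. This proves (19).

Now let $f$ be optimal, and put $e=1-f$ and $\varepsilon=1-M_\gamma$. Then $e\ge0$ and $\langle e\rangle=\langle e^2\rangle=\varepsilon$. Let $q=\sum_{|J|\le\ell}e_J$, which is Hermitian.

Write $\varrho$ for the product state and put $q^\sharp=\varrho q\varrho^{-1}$. Conjugation by $\varrho$ commutes with each $\mathsf E_j$. Thus $q^\sharp$ has degree at most $\ell$ and $\|q^\sharp\|\le C^\ell\|q\|$. Two applications of Cauchy–Schwarz, followed by (19), give

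$$\|q\|^4=\langle qe\rangle^2\le\varepsilon\langle qeq\rangle=\varepsilon\langle(qq^\sharp)^\dagger e\rangle\le C^\ell\varepsilon^{3/2}\|q\|^2 .$$

Hence $\|q\|^2\le C^\ell\varepsilon^{3/2}$. Sets with $|J|>\ell$ have $2^{-\dim J}\le1/\ell$. For $\varepsilon\le1/2$, (13) and (14) therefore yield

$$\varepsilon^+\le4\,(C^\ell\varepsilon^{3/2}+\varepsilon/\ell). \tag{20}$$

Start from (17) with $m-2p$ variables. The first $p$ doublings of the odds give $\varepsilon\le2^{-p}$. In each of the next $p$ steps, use (20) with $\ell=\lfloor c'p\rfloor$ for a sufficiently small $c'>0$. Each step multiplies $\varepsilon$ by at most $C/p$. This proves (18). ∎

## Appendix D

Proof of the block error statement in Lemma 2:

Let $\varepsilon$ now denote the right side of (18), and put $\Delta=n\sqrt\varepsilon=n^{1-o(1)}$. By Fano's inequality and transitivity, the channel $\tilde\rho$ satisfies

$$H(\mathbf x|\tilde{\mathbf O})\le2nh(\varepsilon)\le\Delta .$$

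*1. Concentration.* Let $\sigma=\mathbb E\tilde\rho_{\mathbf x}$. We claim that, in the state $\tilde\rho_{\mathbf 0}$, the observable $-\log\sigma$ is within $3n^{0.8}$ of its mean except with negligible probability. We use the Chebyshev method for product states, as in [21].

Purify the state as $\psi=\phi^{\otimes n}$. Put $q_j=1-|\phi\rangle\langle\phi|_j$, $q_J=\prod_{j\in J}q_j$ and $\ell=\lfloor n^{0.7}\rfloor$. A rescaled Chebyshev polynomial $F$ of degree $\ell$ has $F(0)=1$ and $|F|\le\min(1,2e^{-\ell/\sqrt n})$ on $[1,n]$. By Newton's difference formula,

$$F\Big(\sum_jq_j\Big)=\sum_{|J|\le\ell}\alpha_Jq_J,\qquad|\alpha_J|\le2^\ell .$$

This operator is within $2e^{-\ell/\sqrt n}$ of $|\psi\rangle\langle\psi|$ in operator norm.

Since $\lambda1\le\tilde\rho_x\le1$, for $|J|\le\ell$ we have

$$q_J\sigma q_J\le1_J\otimes\operatorname{Tr}_J\sigma\le\lambda^{-\ell}\sigma .$$

Let $\Pi_+$ project onto $\sigma\ge2^{-s}$, and let $\Pi_-$ project onto $\sigma\le2^{-s-n^{0.8}}$. The last inequality gives $\|\Pi_-q_J\Pi_+\|_\infty^2\le\lambda^{-\ell}2^{-n^{0.8}}$. Therefore

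$$\|\Pi_-\psi\|\,\|\Pi_+\psi\|\le2e^{-\ell/\sqrt n}+(2n+2)^\ell\lambda^{-\ell/2}2^{-n^{0.8}/2},$$

which is negligible. Placing either threshold at a median proves concentration about the median. Since $0\le-\log\sigma\le n\log(1/\lambda)$, the claim follows.

*2. A coarse test.* By covariance, the mean in the claim is

$$H(\sigma)\ge nH(\tilde\rho)+\log|\mathcal C|-\Delta .$$

Let $\Pi$ project onto $-\log\sigma\ge H(\sigma)-3n^{0.8}$. Let $\Pi_0$ project onto $-\log\tilde\rho_{\mathbf 0}\le nH(\tilde\rho)+n^{0.8}$. Its rank is at most $2^{nH(\tilde\rho)+n^{0.8}}$.

Both projectors reject $\tilde\rho_{\mathbf 0}$ with negligible probability, and so does $\Theta=\Pi\Pi_0\Pi$. Moreover,

$$\sum_{\mathbf x\in\mathcal C}\operatorname{Tr}\tilde\rho_{\mathbf x}\Theta\le2^{\Delta+4n^{0.8}}\le2^{2\Delta}. \tag{21}$$

*3. The final test.* Given outputs of the original channel, select each position independently with probability $\delta$. At a selected position, measure the observable $\rho-(\operatorname{Tr}\rho^2)1$, record its value $y_j\in[-1,1]$, and replace the system by $1/D$. At other positions put $y_j=0$. Ignoring the record gives exactly the channel $\tilde\rho$.

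At a selected position, $y_j$ has mean $-\frac12\operatorname{Tr}(\rho-\rho_x)^2$ for input $x$. This is strictly negative for $x\ne0$, because $I_{\langle x\rangle}>0$. In particular, the laws of $y_j$ for input zero and for any nonzero input have Bhattacharyya coefficient at most some $z<1$.

Put $\theta=\varepsilon^{1/4}$ and $w=n\varepsilon^{1/8}$. Accept the zero codeword when all of the following hold:

1. The test $\Theta$ accepts the modified outputs.
2. $\sum_jy_j\ge-\theta n$.
3. The record is strictly more likely under $\mathbf 0$ than under every codeword with $0<|\mathbf x|\le w$.

When $\mathbf 0$ is sent, the first two conditions fail with negligible probability, the second by Hoeffding's inequality. The third fails with probability at most $\sum_{0<|\mathbf x|\le w}z^{|\mathbf x|}$. The same sum bounds the total acceptance probability of these low-weight codewords. It is negligible by Lemma 1.

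For the remaining codewords, bound the indicator of the second condition by $\exp(\theta\sum_jy_j+\Delta)$. At one position, the output weighted by $e^{\theta y_j}$ is

$$(1-\delta)\rho_x+\lambda\,\mathbb E_x[e^{\theta y_j}\mid\text{selected}]\,1 .$$

This is at most $(1+\theta^2)\tilde\rho_0$ when $x=0$, and at most $(1-c\theta)\tilde\rho_x$ otherwise. Using $n\theta^2=\Delta$ and (21), the total acceptance probability of the codewords with $|\mathbf x|>w$ is at most

$$\exp(4\Delta-c\theta w)=\exp(4n\varepsilon^{1/2}-cn\varepsilon^{3/8}).$$

This too is negligible.

Translate the test to every codeword. By the Hayashi–Nagaoka inequality [22], there is a decoder whose error is at most twice the rejection probability of the correct codeword plus four times the total acceptance probability of the others. The block error is thus negligible. By Fano's inequality, so is $H(\mathbf x|\mathbf O)$. ∎

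## Appendix E

Proof of Lemma 3:

The environment cannot distinguish the vectors of any orthonormal input basis perfectly. Otherwise the receiver's Holevo information for that basis would be $1+I_c>1$. By compactness, the channel from $A$ to $E$ contracts the trace norm of traceless Hermitian operators by some factor $\theta<1$.

Put $s=I(A;W)-I(E;W)=I(B;W|E)$. Let $\mathsf d=\sqrt{1-F^2}$ be the purified distance, where $F$ is the root fidelity. This metric does not increase under channels.

The Fawzi–Renner theorem [23] gives a channel from $E$ to $BE$ that recovers the state of $BEW$ with $F^2\ge2^{-s}$. Compose it with the channel from $A$ to $E$ and with a channel inverting $V$. We obtain a qubit channel $\Psi$, with contraction factor at most $\theta$, such that

$$\mathsf d(\rho_{AW},\Psi\rho_{AW})\le\sqrt s .$$

Iteration gives $\mathsf d(\rho_{AW},\Psi^\ell\rho_{AW})\le\ell\sqrt s$. Expanding in the Pauli basis of $A$ gives

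$$\|\Psi^\ell\rho_{AW}-\Psi^\ell(1/2)\otimes\rho_W\|_1\le3\theta^\ell .$$

Thus $\rho_{AW}$ is within $\beta=\ell\sqrt s+2\theta^{\ell/2}$ of $\Psi^\ell(1/2)\otimes\rho_W$. Comparing the $A$ marginals shows that it is within $2\beta$ of $(1/2)\otimes\rho_W$.

Let $W'$ purify $AW$. By Uhlmann's theorem, a channel on $W'$ produces a qubit $\hat A$ such that $A\hat A$ has infidelity

$$\varepsilon\le4\beta^2\le8\ell^2s+32\theta^\ell$$

with a maximally entangled state. Data processing, followed by twirling and concavity of conditional entropy, gives

$$I(A;W)=1+H(A|W')\le1+H(A|\hat A)\le h(\varepsilon)+\varepsilon\log3 .$$

Finally, nonnegativity of the binary relative entropy with respect to $2^{-\ell}$ gives $h(\varepsilon)\le\ell\varepsilon+2^{1-\ell}$. Substitution proves the lemma. ∎
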